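\documentclass[a4paper,oneside,11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\sfB}{{\sf B}}
\newcommand{\sfC}{{\sf C}}
\newcommand{\sfr}{{\sf r}}
\newcommand{\sfb}{{\sf b}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Continuity of the phase transition for the random-cluster model
with $1\le q\le 2$ in every dimension}
\author{Claude}
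\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that the wired random-cluster measure on $\bbZ^d$ has no infinite
  cluster at the critical point, for every dimension $d\ge2$ and every cluster
  weight $1<q<2$. Together with the known cases of Bernoulli percolation and
  the Ising model, this establishes the continuity of the phase transition for
  all $q\in[1,2]$. Among cluster weights $q\ge1$, this is the whole range in
  which continuity is predicted regardless of the dimension.

  The main new tool is a comparison between free and wired boundary conditions,
  valid on every finite graph when $1\le q<2$. If a family of clusters avoiding
  the boundary has wired probability $\ep$, then its free probability is at
  most $\ep^{(2-q)^2/q^2}$. Moreover, the free probability of reaching the
  boundary is at least $2-q$ times the wired one, and this constant is optimal.
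\end{abstract}

Section~\ref{sec:lattice} deals with the lattice $\bbZ^d$, and
Section~\ref{sec:finite} with inequalities on finite graphs. The first section
uses the second only through Theorem~\ref{thm:comparison}, and the second can be
read on its own.

\paragraph{General notation.} Let $G=(V,E)$ be a finite graph with edge
parameters $p_e\in[0,1]$, and let $q\ge1$. A configuration is a set
$\omega\subset E$, whose elements are the {\em open} edges. The {\em clusters}
are the connected components of $(V,\omega)$, regarded as subgraphs of $G$, and
$\sfC_o$ is the cluster of the vertex $o$. We write $X\lr Y$ if some cluster
meets both $X$ and $Y$, and $X\nlr Y$ otherwise. For $A\subset V$, let
$k(\omega;A)$ be the number of clusters that do not meet $A$. The random-cluster
measure {\em wired on $A$} is the probability measure
$$\phi_G^A[\omega]\ \propto\ q^{k(\omega;A)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e),$$
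and $\phi_G:=\phi_G^\emptyset$ is the {\em free} measure. We use the following
facts from \cite[Chapter 3]{Gri06} throughout.
\begin{itemize}[noitemsep]
\item ({\em Monotonicity}) The measure $\phi_G^A$ satisfies the FKG inequality.
  It is stochastically increasing in $A$ and in each $p_e$.
\item ({\em Markov property}) Conditioning an edge $e$ to be open, resp.\
  closed, amounts to setting $p_e=1$, resp.\ $p_e=0$.
\item ({\em Finite energy}) Given all other edges, $e$ is open with a
  probability between $p_e/q$ and $p_e$.
\end{itemize}

\section{The random-cluster model on $\bbZ^d$}\label{sec:lattice}

\subsection{The main result}

Let $d\ge2$. Distances in $\bbZ^d$ are measured in the $\ell^\infty$ norm. Set
$\Lambda_n:=\{-n,\dots,n\}^d$, $\Lambda_n(v):=v+\Lambda_n$ and
$\partial\Lambda_n:=\Lambda_n\setminus\Lambda_{n-1}$. Give every
nearest-neighbor edge the parameter $p$, and let $\phi^1_{p,q}$ be the weak limit
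of $\phi_{\Lambda_n}^{\partial\Lambda_n}$. It is the largest infinite-volume
random-cluster measure, and it is ergodic under translations. The critical point
$$p_c=p_c(q,d):=\inf\{p:\phi^1_{p,q}[0\lr\infty]>0\}$$
belongs to $(0,1)$. We refer to \cite[Chapters 4 and 5]{Gri06} for these facts.

\begin{theorem}\label{thm:main}
  For every $d\ge2$ and every $q\in[1,2]$,
  $$\phi^1_{p_c,q}[0\lr\infty]=0.$$
\end{theorem}

The cases $q=1$ and $q=2$ are known (see Section~\ref{sec:comments}), and we
prove the theorem for $1<q<2$.

\bigbreak
Here is the plan. We assume that there is an infinite cluster at some parameter
$p$, and we construct one at some $p'<p$. The construction follows the
renormalization scheme that Kozma and Nitzan \cite{KN24} designed for Bernoulli
percolation. Their scheme rests on a connection inequality which is now known
for all $q\ge1$ (Theorem~\ref{thm:KN} below). This inequality cannot be enough,
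since the conclusion of Theorem~\ref{thm:main} is false for large $q$.

Two things go wrong when $q>1$. First, the hypothesis concerns wired boundary
conditions, whereas renormalization needs connections in a box to be likely
under free boundary conditions imposed on that same box. Second, the scheme uses
the independence between the inside of a box and the places where the cluster of
the origin arrives on its boundary.

One inequality resolves both problems. In Theorem~\ref{thm:comparison} we show
that for $q<2$, on any finite graph, every event $\calE\subset\{o\nlr A\}$
determined by $\sfC_o$ satisfies
\begin{equation}\label{eq:holder}
  \phi_G[\calE]\le\phi_G^A[\calE]^\gamma,\qquad\text{where }
  \gamma:=\Big(\frac{2-q}{q}\Big)^2.
\end{equation}
The exponent does not depend on the graph, so connections that are very likely
under wired boundary conditions remain very likely under free ones. This settles
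the first problem. For the second, we delete the inside of the box and sample the
free measure on what remains. This sample is independent of the inside and is
dominated by the true configuration. By \eqref{eq:holder}, it still connects the
origin to many points of a suitably chosen box.

\subsection{Comments and consequences}\label{sec:comments}

\begin{description}
\item[Bibliographical comments.] For $q=2$, Theorem~\ref{thm:main} states that
  the spontaneous magnetization of the Ising model vanishes at $\beta_c$. This
  is due to \cite{Yan52} for $d=2$, \cite{AF86} for $d\ge4$ and \cite{ADS15} for
  $d=3$. The last two proofs use random currents and the infrared bound, neither
  of which is available for non-integer $q$.

  For $q=1$, Kozma and Nitzan \cite{KN24} reduced the statement in every
  dimension to a conjectured inequality. That inequality was proved in 2026
  \cite{Led26,Ope26}; see \cite{Bla26,Gou26,Jor26} for expositions. Jiang, Lang
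  and Sun \cite{JLS26} extended it to all $q\ge1$, and suggested that it might
  help to decide whether there is percolation at criticality.

  For $d=2$, the transition is continuous when $1\le q\le4$ \cite{DST17} and
  discontinuous when $q>4$ \cite{DGHMT21}. Both proofs are specific to the
  plane. For $d\ge3$, we know of no published proof of continuity for any
  $q\in(1,2)$.

\item[The range of $q$.] It is conjectured that the transition is continuous for
  $q<Q(d)$ and discontinuous for $q>Q(d)$, with $Q(d)=2$ for $d\ge6$; see
  \cite[Section 6.4]{Gri06}. In these dimensions, Theorem~\ref{thm:main} proves
  the continuous half of the conjecture. Discontinuity is known for large $q$ in
  each dimension \cite{LMMRS91}, for each integer $q\ge3$ in large dimension
  \cite{BC03}, and for every $q>2$ on the complete graph \cite{BGJ96}.

\item[Sharpness and continuity.] The proof of sharpness given in \cite{DT16}
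  treats $q=1$ and $q=2$ in parallel, and sharpness for all $q\ge1$ was obtained
  in \cite{DRT19}. These results give exponential decay for $p<p_c$ and a lower
  bound on the density of the infinite cluster for $p>p_c$. They leave open
  whether this density jumps at $p_c$. The map $p\mapsto\phi^1_{p,q}[0\lr\infty]$
  is right-continuous, so Theorem~\ref{thm:main} gives
  $$\lim_{p\searrow p_c}\phi^1_{p,q}[0\lr\infty]=0\qquad\text{for }1\le q\le2.$$
  Our proof does not use sharpness, and it gives no rate for this convergence.

\item[Origin of the arguments.] Seeds, steering and dynamic renormalization go
  back to Grimmett and Marstrand \cite{GM90}. The form of Lemma~\ref{lem:gluing},
  the use of conditional connection probabilities to define relay points, and
  the slicing argument of Lemma~\ref{lem:corridor} are taken from \cite{KN24}.
  What is new is Theorem~\ref{thm:comparison}, and its use as a substitute for
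  independence in Lemmas~\ref{lem:facet} and~\ref{lem:gluing}. We write out the
  whole renormalization, since boundary conditions must be tracked at each step.
\end{description}

\subsection{Preliminaries}

\paragraph{The Kozma--Nitzan inequality.} Apart from classical facts, the only
result that we use without proof is the following.

\begin{theorem}[\cite{JLS26}; see also {\cite[Sections 1 and 5]{Jor26}}]\label{thm:KN}
  Let $q\ge1$, and let $G$ be a finite graph with arbitrary edge parameters in
  $[0,1]$. For every vertex $o$ and all nonempty sets of vertices $X$ and $T$,
  $$\phi_G[o\lr T]\ \ge\ \phi_G[o\lr X]\cdot\min_{x\in X}\phi_G[x\lr T].$$
\end{theorem}

\paragraph{Partially revealed configurations.} Until the end of
Section~\ref{sec:lattice}, we fix $d\ge2$, $q\in(1,2)$ and $p\in(0,1)$ such that
\begin{equation}\label{eq:hyp}
  \phi^1_{p,q}[0\lr\infty]>0.
\end{equation}
All constants may depend on $d$, $q$ and $p$.

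Let $U$ and $\eta$ be disjoint finite sets of edges of $\bbZ^d$. We denote by
$\bbP_U^\eta$ the free random-cluster measure with parameter $p$ on $U$,
parameter $1$ on $\eta$, and parameter $0$ elsewhere. One should think of $\eta$
as the open edges found so far, and of $U$ as a region still to be explored.
Monotonicity shows that
\begin{equation}\label{eq:mon}
  \bbP_{U'}^{\eta'}\text{ dominates }\bbP_U^\eta\quad\text{whenever }
  \eta\subset\eta'\text{ and }U\cup\eta\subset U'\cup\eta'.
\end{equation}
For $\xi\subset W\subset U$, the Markov property reads
$\bbP_U^\eta[\,\cdot\mid\omega\cap W=\xi]=\bbP_{U\setminus W}^{\eta\cup\xi}$.

For a finite set $D\subset\bbZ^d$, let $E(D)$ be the set of edges with both
endpoints in $D$, and set $\bbP_D:=\bbP_{E(D)}^\emptyset$. We say that $D$ is
{\em open} if every edge of $E(D)$ is open. A {\em box} is a product of finite
intervals of $\bbZ$. For a box $B$, we set $B^j:=B+\Lambda_j$.

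\subsection{Proof of Theorem~\ref{thm:main}}

We show that \eqref{eq:hyp} implies $\phi^1_{p',q}[0\lr\infty]>0$ for some
$p'<p$. Hence \eqref{eq:hyp} cannot hold at $p=p_c$. The argument relies on the
following lemma, which is proved in Section~\ref{sec:move}. It is essential that
$\delta$ does not depend on $K$.

\begin{lemma}\label{lem:move}
  For every $\ep\in(0,1)$ there exists $\delta=\delta(\ep)\in(0,\ep]$ such that,
  for every $K\ge1$, one can find integers $r_0\ge m\ge1$ with the following
  properties. Let $r\ge r_0$, let $D$ be a box of diameter at most $Kr$, and let
  $T=\Lambda_{3r}(w)$ be contained in $D$.
  \begin{enumerate}
  \item\label{item:seed} If $\Lambda_{3r}\subset D$, then
    $\bbP_D[0\lr T\mid\Lambda_m\text{ open}]\ge1-\ep$.
  \item\label{item:move} If $0\notin D$ and $B$ is a box with $B^{4r}\subset D$,
    then for all disjoint finite sets of edges $U\supset E(D)$ and $\eta$,
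    $$\bbP_U^\eta[0\lr B]\ge1-\delta\quad\Longrightarrow\quad
      \bbP_U^\eta[0\lr T]\ge1-\ep.$$
  \end{enumerate}
\end{lemma}

\paragraph{Constants and geometry.} Fix $\ep>0$ such that $1-12\ep$ exceeds the
critical parameter of site percolation on $\bbZ^2$. Set $\delta_0:=\delta(\ep)$
and $\delta_1:=\delta(\delta_0)$, and choose an integer $K$ with
$(1-\delta_1)^K\le\ep$. Take $r$ large enough for Lemma~\ref{lem:move} to apply
both with $(\ep,100K)$ and with $(\delta_0,100K)$. Let $m$ be the integer
associated with $(\ep,100K)$. Finally, set
$$n:=10Kr\qquad\text{and}\qquad t_j:=2n+10rj\quad\text{for }0\le j\le K,$$
so that $t_0=2n$ and $t_K=3n$.

The points of $\bbZ^2\times\{0\}^{d-2}$ are called {\em sites}. To a site $x$ we
attach the boxes
$$Q_x:=\Lambda_{2n}(6nx)\qquad\text{and}\qquad T_x:=\Lambda_{3r}(6nx).$$
Given an ordered pair $(x,y)$ of neighboring sites, the {\em level} of
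$u\in\bbZ^d$ is the scalar product $(u-6nx)\cdot(y-x)$. Let $\sfB_{xy}(s,t;h)$ be
the box of points with level in $[s,t]$ that lie within distance $h$ of the line
through $6nx$ and $6ny$. We use a wide box and a narrow one,
$$D_{xy}:=\sfB_{xy}(-2n,8n;2n)\qquad\text{and}\qquad N_{xy}:=\sfB_{xy}(-n,7n;n).$$
The wide box is the smallest box containing $Q_x\cup Q_y$, and its diameter is
$100Kr$. For $0\le j\le K$, define
\begin{align*}
  W^j_{xy}&:=\{e\in E(D_{xy}):e\text{ has an endpoint of level larger than }t_j\},\\
  S^j_{xy}&:=E(N_{xy})\cap(W^0_{xy}\setminus W^j_{xy}).
\end{align*}
Thus $S^j_{xy}$ consists of the first $j$ slices of the narrow box outside $Q_x$,
and $W^j_{xy}$ is the part of the wide box lying beyond these slices. Note that
$W^0_{xy}=E(D_{xy})\setminus E(Q_x)$ and that $W^j_{xy}\supset E(Q_y)$.

\begin{lemma}\label{lem:corridor}
  Let $y$ and $z\ne0$ be neighboring sites. Let $\eta$ and $W$ be disjoint finite
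  sets of edges, both disjoint from $W^0_{yz}$. Set
  $$U:=W\cup\big(E(N_{yz})\cap W^0_{yz}\big)\qquad\text{and}\qquad
    \eta_j:=\eta\cup\big(\omega\cap(W\cup S^j_{yz})\big).$$
  Call an index $j\in\{0,\dots,K-1\}$ {\em good} if
  \begin{equation}\label{eq:good}
    \bbP_{W^j_{yz}}^{\eta_j}[0\lr T_z]\ge1-\delta_0.
  \end{equation}
  If $\bbP_U^\eta[0\lr T_z]\ge1-\ep$, then
  $\bbP_U^\eta[\text{there is a good index}]\ge1-2\ep$.
\end{lemma}

\begin{proof}
  We work under $\bbP_U^\eta$. Let $F_j:=\sfB_{yz}(t_j,t_j;n)$. Since $z\ne0$,
  the origin does not belong to $\sfB_{yz}(t_0,8n;2n)$. Every edge touching a
  vertex of $N_{yz}$ of level larger than $t_0$ belongs to $W^0_{yz}$, so it can
  be open only if it lies in $E(N_{yz})$. An open path from $0$ must therefore
  visit $F_j$ before it visits a vertex of $N_{yz}$ of level larger than $t_j$.
  Consequently, the event $\{0\lr F_j\}$ is determined by $\eta_j$, and it
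  contains $\{0\lr T_z\}$.

  Let $j<K$. Apply Item~\ref{item:move} of Lemma~\ref{lem:move} with $\delta_0$
  in place of $\ep$, with $B=F_{j+1}$ and with $D=\sfB_{yz}(t_j+1,8n;2n)$.
  Together with the Markov property and \eqref{eq:mon}, it shows that if $j$ is
  not good, then
  $$\bbP_U^\eta[0\lr F_{j+1}\mid\eta_j]\le
    \bbP_{W^j_{yz}}^{\eta_j}[0\lr F_{j+1}]<1-\delta_1.$$
  By successive conditioning, the probability that $0$ is connected to each of
  $F_1,\dots,F_K$ while no index is good is at most $(1-\delta_1)^K\le\ep$. The
  lemma follows.
\end{proof}

\paragraph{Lowering the parameter.} If $p$ is replaced by $p'<p$ in the
definition of $\bbP_U^\eta$, the probability of each configuration is multiplied
by at least $\big(\frac{p'(1-p)}{p(1-p')}\big)^{|U|}$, whatever $\eta$ is. Fix
$p'<p$ such that this factor is at least $1-\ep$ when $|U|\le2|E(D_{xy})|$.

Sample $\omega$ according to $\phi^1_{p',q}[\,\cdot\mid\Lambda_m\text{ open}]$,
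and regard the edges of $E(\Lambda_m)$ as revealed. Suppose that finitely many
edges have been revealed, and let $\eta$ be the set of those that are open. Let
$U$ be a set of at most $2|E(D_{xy})|$ unrevealed edges. By the Markov property
and monotonicity, every increasing event $\calE$ depending on the edges of $U$
has conditional probability at least
\begin{equation}\label{eq:lower}
  \bbP_U^\eta[\calE]-\ep.
\end{equation}

\paragraph{The exploration.} We examine sites one at a time, and each examined
site is accepted or rejected. The first one is the origin. Afterwards, as long as
this is possible, we choose by a fixed rule an unexamined site $y$ together with
an accepted neighbor $x$. Let $\eta$ be the set of open edges revealed before the
examination of $y$. This examination goes as follows.
\begin{itemize}[noitemsep]
\item Reveal the set $W:=W^{j(x,y)}_{xy}$, where $j(x,y)$ is the index stored when
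  $x$ was examined. If $y=0$, take $W:=E(Q_0)\setminus E(\Lambda_m)$ instead.
\item For each unexamined neighbor $z$ of $y$, reveal
  $S^0_{yz}\subset S^1_{yz}\subset\dots\subset S^{K-1}_{yz}$ in turn, stopping at
  the first index that is good in the sense of \eqref{eq:good}. Store this index
  as $j(y,z)$.
\item Accept $y$ if a good index was found for each such $z$, and reject it
  otherwise.
\end{itemize}

Let us check that Lemma~\ref{lem:corridor} applies to each such pair $(y,z)$. For
an unordered pair of neighboring sites, set
$I_{xy}:=E(D_{xy})\setminus(E(Q_x)\cup E(Q_y))$. The sets of the form $E(Q_x)$
and $I_{xy}$ are pairwise disjoint. The examination of $y$ reveals only $E(Q_y)$,
some edges of $I_{xy}$, and sets $S^j_{yz}\subset I_{yz}$. Hence, when the
examination of $y\ne0$ begins, the revealed edges of $E(D_{xy})$ are those of
$E(Q_x)\cup S^{j(x,y)}_{xy}$, and $W$ is unrevealed. For the same reason, for
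every $y$ and every unexamined neighbor $z$, the set
$W^0_{yz}=I_{yz}\cup E(Q_z)$ is unrevealed and disjoint from $W$.

It remains to verify that $\bbP_U^\eta[0\lr T_z]\ge1-\ep$. For $y=0$, this follows
from \eqref{eq:mon} and Item~\ref{item:seed} of Lemma~\ref{lem:move} with
$D=N_{0z}$. For $y\ne0$, the index $j(x,y)$ was good, and the set of revealed open
edges has only grown since then. Thus \eqref{eq:mon} gives
$\bbP_U^\eta[0\lr T_y]\ge1-\delta_0$. Since $U\supset E(N_{yz})$ and
$0\notin N_{yz}$, the required bound is given by Item~\ref{item:move} of
Lemma~\ref{lem:move} with $B=T_y$ and $D=N_{yz}$.

By \eqref{eq:mon}, the existence of a good index is an increasing event depending
on the edges of $U$. Lemma~\ref{lem:corridor} and \eqref{eq:lower} show that its
conditional probability is at least $1-3\ep$. Hence, given all previous
examinations, $y$ is accepted with probability at least $1-12\ep$. The set of
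accepted sites therefore dominates the cluster of the origin for site percolation
on $\bbZ^2$ with this parameter (see \cite[Lemma 1]{GM90}), and it is infinite
with positive probability.

Finally, when $y$ is examined from $x$ we have $\bbP_W^\eta[0\lr T_y]>0$, so $0$
is joined to $D_{xy}$ by edges of $\eta\subset\omega$. If infinitely many sites
are accepted, the cluster of the origin is thus infinite. Since $\Lambda_m$ is
open with positive probability, we obtain $\phi^1_{p',q}[0\lr\infty]>0$.\qed

\subsection{Proof of Lemma~\ref{lem:move}}\label{sec:move}

We begin by converting \eqref{eq:hyp} into an estimate under free boundary
conditions. A {\em facet} of $\Lambda_r$ is one of the $d2^d$ sets
$$\{u\in\Lambda_r:\sigma_iu_i=r\text{ and }\sigma_ju_j\ge0\text{ for all }j\},
  \qquad 1\le i\le d,\quad\sigma\in\{-1,1\}^d.$$

\begin{lemma}\label{lem:facet}
  For every $\ep>0$ there exists $m\ge1$ such that, for all $r>m$ and every facet
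  $F$ of $\Lambda_r$,
  $$\bbP_{\Lambda_r}[0\lr F\mid\Lambda_m\text{ open}]\ge1-\ep.$$
\end{lemma}

\begin{proof}
  Let $G$ be the graph $(\Lambda_r,E(\Lambda_r))$ with parameter $1$ on
  $E(\Lambda_m)$ and $p$ elsewhere, so that $\phi_G$ is the measure in the
  statement. The facets cover $\partial\Lambda_r$ and are images of each other
  under symmetries of $G$. Using the FKG inequality, then \eqref{eq:holder}, and
  then monotonicity, we find
  $$\phi_G[0\nlr F]^{d2^d}\le\phi_G[0\nlr\partial\Lambda_r]
    \le\phi_G^{\partial\Lambda_r}[\Lambda_m\nlr\partial\Lambda_r]^\gamma
    \le\phi^1_{p,q}[\Lambda_m\nlr\infty]^\gamma.$$
  By \eqref{eq:hyp} and ergodicity, the right-hand side tends to $0$ as $m$ tends
  to infinity.
\end{proof}

The next lemma extends a connection from a box to any target that is easily
reached from open cubes placed near this box. The constant $\delta$ does not
depend on the size of these cubes.

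\begin{lemma}\label{lem:gluing}
  For every $\ep\in(0,1)$ there exists $\delta=\delta(\ep)\in(0,\ep]$ such that,
  for every $m\ge1$, there exists $R=R(\ep,m)>m$ with the following property. Let
  $B$ be a box with $0\notin B^R$, let $D\supset B^{2R}$ be finite, and let
  $T\subset D$ satisfy
  \begin{equation}\label{eq:target}
    \bbP_D[v\lr T\mid\Lambda_m(v)\text{ open}]\ge1-\delta
    \qquad\text{for all }v\in B^R.
  \end{equation}
  Then, for all disjoint finite sets of edges $U$ and $\eta$ with
  $E(B^R)\subset U$ and $E(D)\subset U\cup\eta$,
  $$\bbP_U^\eta[0\lr B]\ge1-\delta\quad\Longrightarrow\quad
    \bbP_U^\eta[0\lr T]\ge1-\ep.$$
\end{lemma}

\begin{proof}
  Set $\ep':=\ep/3$, and choose $\delta>0$ with $\delta^\gamma\le\ep'/3$ and
  $\delta\le(\ep')^2/8$. Given $m$, let
  $$\rho:=\sup_{L\ge m}\bbP_{\Lambda_L}[\Lambda_m\text{ open}]>0.$$
  Choose the following integers, in this order:
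  \begin{itemize}[noitemsep]
  \item $L\ge m$ such that $\bbP_{\Lambda_L}[\Lambda_m\text{ open}]\ge\rho/2$;
  \item $\ell$ such that a binomial variable with parameters $(\ell,\rho/2)$ is
    smaller than $\ell\rho/4$ with probability at most $\ep'/2$;
  \item $k:=\ell|\Lambda_{4L}|$;
  \item $M$ such that a binomial variable with parameters $(M,p/q)$ is smaller
    than $2dk$ with probability at most $\ep'/3$;
  \item $R>L$ such that $(1-p)^{-M}(R-m)^{-\gamma}\le\ep'/3$.
  \end{itemize}
  Write $\mu:=\bbP_U^\eta$, and assume that $\mu[0\lr B]\ge1-\delta$. Let
  $\calE_j$ be the event that the distance between $\sfC_0$ and $B$ equals $j+1$.
  These events are disjoint, so we may fix $j\in\{m,\dots,R-1\}$ with
  $\mu[\calE_j]\le1/(R-m)$. Set
  $$A:=B^j\qquad\text{and}\qquad\nu:=\bbP_{U\setminus E(A)}^\eta.$$
  Observe that all edges touching $A$ belong to $U$.

  \bigbreak
  \noindent{\em Claim 1: With $\nu$-probability at least $1-\ep'$, the cluster
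  $\sfC_0$ contains at least $k$ vertices of $A$.}

  \begin{proof}[Proof of Claim 1]
    Let $\calE\subset\{0\nlr A\}$ be determined by $\sfC_0$. Under $\mu$, given
    that $\sfC_0=C$ with $C$ disjoint from $A$, the edges not touching $C$ follow
    the free measure on the graph deprived of $C$. The conditional probability
    that $A$ is open is therefore at most $\mu[A\text{ open}]$. By Bayes' formula,
    $\mu[\calE\mid A\text{ open}]\le\mu[\calE]$. Outside $E(A)$, the measure
    $\mu[\,\cdot\mid A\text{ open}]$ coincides with the measure obtained from
    $\nu$ by wiring $A$. Thus \eqref{eq:holder} gives
    $\nu[\calE]\le\mu[\calE]^\gamma$. In particular,
    \begin{equation}\label{eq:transfer}
      \nu[0\nlr A]\le\delta^\gamma\qquad\text{and}\qquad
      \nu[\calE_j]\le(R-m)^{-\gamma}.
    \end{equation}

    Let $\sfC'$ be the cluster of $0$ formed with the open edges that do not touch
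    $A$, and let $N$ be the number of edges of $\bbZ^d$ between $\sfC'$ and $A$.
    If $N=0$, then $0\nlr A$. If $N\ge1$ and these $N$ edges are closed, then
    $\calE_j$ occurs. Finite energy and \eqref{eq:transfer} yield
    $$\nu[N\le M]\le\delta^\gamma+(1-p)^{-M}(R-m)^{-\gamma}\le2\ep'/3.$$
    Now condition on $\sfC'$, and suppose that $N>M$. By finite energy and the
    choice of $M$, at least $2dk$ of the $N$ edges are open with probability at
    least $1-\ep'/3$. These edges have at least $k$ distinct endpoints in $A$.
  \end{proof}

  From now on, $\xi$ denotes $\omega\cap E(A)$. Define the set of {\em relays}
  $$\calR(\xi):=\big\{x\in A:\bbP_D[x\lr T\mid\xi]\ge1-\ep'\big\}.$$
  By \eqref{eq:mon}, this set is increasing in $\xi$.

  \bigbreak
  \noindent{\em Claim 2: For every deterministic set $X\subset A$ with $|X|\ge k$,
  we have $\mu[\calR(\xi)\cap X\ne\emptyset]\ge1-\ep'$.}

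  \begin{proof}[Proof of Claim 2]
    The event is increasing and $\mu$ dominates $\bbP_D$, so we may work under
    $\bbP_D$. Select greedily $x_1,\dots,x_\ell\in X$ at mutual distances larger
    than $4L$. Since $j\ge m$, there are vertices $v_i$ with
    $x_i\in\Lambda_m(v_i)\subset A$. The boxes $\Lambda_L(v_i)$ are disjoint and
    contained in $D$.

    Let $O_i$ be the event that $\Lambda_m(v_i)$ is open. Given the edges outside
    $E(\Lambda_L(v_i))$, its probability is at least $\rho/2$. Hence, with
    probability at least $1-\ep'/2$, at least $\ell\rho/4$ of the events $O_i$
    occur.

    The event $O_i':=O_i\cap\{x_i\notin\calR(\xi)\}$ is determined by $\xi$, and
    on this event $\bbP_D[v_i\nlr T\mid\xi]>\ep'$. Moreover,
    $\bbP_D[O_i]\le\rho$ by monotonicity. Thus \eqref{eq:target} gives
    $$\ep'\,\bbP_D[O_i']\le\bbP_D[O_i,\ v_i\nlr T]\le\delta\rho.$$
    By Markov's inequality, the probability that at least $\ell\rho/4$ of the
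    events $O_i'$ occur is at most $4\delta/\ep'\le\ep'/2$. With probability at
    least $1-\ep'$, there is therefore an index $i$ such that $O_i$ occurs and
    $O_i'$ does not. The corresponding vertex $x_i$ is a relay.
  \end{proof}

  For every value of $\xi$, the measure
  $\mu[\,\cdot\mid\xi]=\bbP_{U\setminus E(A)}^{\eta\cup\xi}$ dominates $\nu$.
  Exchanging the order of summation and using the two claims, we get
  \begin{align*}
    \mu[0\lr\calR(\xi)]
    &\ge\sum_{\zeta\subset E(A)}\mu[\xi=\zeta]\,\nu[0\lr\calR(\zeta)]\\
    &=\sum_{X\subset A}\nu[\sfC_0\cap A=X]\,\mu[\calR(\xi)\cap X\ne\emptyset]
    \ \ge\ (1-\ep')^2.
  \end{align*}
  The measure $\mu[\,\cdot\mid\xi]$ also dominates $\bbP_D[\,\cdot\mid\xi]$, so it
  connects each relay to $T$ with probability at least $1-\ep'$. Applying
  Theorem~\ref{thm:KN} to this measure, we obtain
  $$\mu[0\lr T\mid\xi]\ge(1-\ep')\,\mu[0\lr\calR(\xi)\mid\xi].$$
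  Averaging over $\xi$ gives $\mu[0\lr T]\ge(1-\ep')^3\ge1-\ep$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:move}]
  Let $\delta(\cdot)$ be the function of Lemma~\ref{lem:gluing}. An {\em
  $r$-path} is a sequence $z_0=0,z_1,\dots,z_k$ in which each increment is $\pm r$
  times a coordinate vector. We first prove the following statement by induction
  on $k$.
  \begin{quote}
    {\em For every $\ep\in(0,1)$, there exist integers $m$ and $a$ such that, for
    all large enough $r$, every $r$-path $z_0,\dots,z_k$ and every finite set $D$
    containing all the boxes $\Lambda_{3r}(z_i)$,}
    \begin{equation}\label{eq:path}
      \bbP_D[0\lr\Lambda_{r+a}(z_k)\mid\Lambda_m\text{ open}]\ge1-\ep.
    \end{equation}
  \end{quote}
  By monotonicity, $m$ and $a$ may always be increased. The case $k=0$ is
  trivial, so let $k\ge1$. Set $\delta:=\delta(\ep)$. Let $m'$ be given by
  Lemma~\ref{lem:facet} applied with $\delta$, and set $R:=R(\ep,m')$. Let
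  $m\ge m'$ and $a$ be given by the induction hypothesis applied with $\delta$.
  Define
  $$a':=a+R+m,\qquad B:=\Lambda_{r+a}(z_{k-1}),\qquad T':=\Lambda_{r+a'}(z_k),$$
  and assume that $r\ge a'$. Then $B^{2R}$ and $T'$ are contained in $D$.

  Let $v\in B^{R+m}=\Lambda_{r+a'}(z_{k-1})$. The box $\Lambda_r(v)$ is contained
  in $D$, and one of its facets is contained in $T'$. Indeed, it suffices to take
  the face in the direction $z_k-z_{k-1}$ and, in every other coordinate, the sign
  pointing from $v$ towards $z_{k-1}$. Lemma~\ref{lem:facet} and monotonicity give
  \begin{equation}\label{eq:steer}
    \bbP_D[v\lr T'\mid\Lambda_{m'}(v)\text{ open}]\ge1-\delta
    \qquad\text{for all }v\in B^{R+m}.
  \end{equation}
  If $0\in B^{R+m}$, then \eqref{eq:steer} with $v=0$ implies \eqref{eq:path} with
  $a'$ in place of $a$, since $m\ge m'$ and $\delta\le\ep$. Otherwise, $\Lambda_m$
  is disjoint from $B^R$. The same conclusion then follows from the induction
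  hypothesis and Lemma~\ref{lem:gluing}, applied with $m'$, $T'$,
  $\eta=E(\Lambda_m)$ and $U=E(D)\setminus\eta$. This completes the induction.

  We can now prove Item~\ref{item:seed}. Moving from $0$ towards $w$ one
  coordinate at a time, without overshooting, we obtain an $r$-path with $k\le dK$
  steps that ends within distance $r$ of $w$. The box $D$ contains $\Lambda_{3r}$
  and $\Lambda_{3r}(w)$, so it contains each $\Lambda_{3r}(z_i)$. Choose $m$ and
  $a$ that work for all $k\le dK$. For $r\ge a$ we have
  $\Lambda_{r+a}(z_k)\subset T$, and Item~\ref{item:seed} follows from
  \eqref{eq:path}.

  For Item~\ref{item:move}, let $\tilde m$ be given by Item~\ref{item:seed}
  applied with $(\delta(\ep),K)$, and set $R:=R(\ep,\tilde m)$. If $r\ge R$, then
  $B^{2R}\subset D$ and $\Lambda_{3r}(v)\subset D$ for all $v\in B^R$. For $r$
  large enough, Item~\ref{item:seed} translated by $v$ shows that
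  \eqref{eq:target} holds with $\tilde m$. Lemma~\ref{lem:gluing} concludes the
  proof.
\end{proof}

\section{Free and wired boundary conditions}\label{sec:finite}

\subsection{The main result}

In this section, $G=(V,E)$ is any finite graph, with arbitrary edge parameters in
$[0,1]$.

\begin{theorem}\label{thm:comparison}
  Let $1\le q<2$, $o\in V$ and $A\subset V\setminus\{o\}$.
  \begin{enumerate}
  \item\label{item:holder} For every event $\calE\subset\{o\nlr A\}$ determined by
    $\sfC_o$,
    $$\phi_G[\calE]\le\phi_G^A[\calE]^{(2-q)^2/q^2}.$$
  \item\label{item:arm} We have $\phi_G[o\lr A]\ge(2-q)\,\phi_G^A[o\lr A]$.
  \end{enumerate}
\end{theorem}

For the proof, we reveal the cluster of $o$ edge by edge, and we follow three
partition functions along the way. In the first, $A$ is left free. In the second,
$A$ is wired to the explored set. In the third, $A$ is wired but forbidden to
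connect to the explored set. Lemma~\ref{lem:three} below compares the effects of
one edge on these three quantities. It implies that a suitable product of their
powers is concave in the weight of the edge being revealed, and the theorem
follows by iteration. The lemma itself is derived from an inequality of GHS type.

\subsection{Comments and consequences}

\begin{enumerate}
\item The constant $2-q$ in Item~\ref{item:arm} is optimal. Let $G$ be the binary
  tree of depth $n$, with root $o$ and set of leaves $A$, and let $p_e=q/(1+q)$.
  Denote by $u_n$ and $m_n$ the free and wired probabilities of $\{o\lr A\}$. The
  series and parallel laws give
  $$u_{n+1}=u_n-\frac{u_n^2}4\qquad\text{and}\qquad
    m_{n+1}=\frac{m_n-(2-q)m_n^2/4}{1+(q-1)m_n^2/4}.$$
  Hence $u_n\sim4/n$ and, for $q<2$, $m_n\sim4/((2-q)n)$. For $q=2$ one finds
  $m_n\sim\sqrt{2/n}$, so no positive constant works for the Ising model. Our
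  method does not reprove the case $q=2$ of Theorem~\ref{thm:main}.

\item Item~\ref{item:arm} passes to infinite volume, with no assumption of
  symmetry or amenability.
  \begin{proposition}
    Let $1\le q<2$, and let $\phi^0$ and $\phi^1$ be the free and wired
    random-cluster measures, with the same parameters, on an infinite, connected
    and locally finite graph. For every vertex $o$,
    $$\phi^0[o\lr\infty]\ge(2-q)\,\phi^1[o\lr\infty].$$
  \end{proposition}
  \begin{proof}
    Let $G_n$ and $A_n$ be the ball and the sphere of radius $n$ around $o$. By
    monotonicity,
    $$\phi^0[o\lr A_n]\ge\phi_{G_n}[o\lr A_n]
      \ge(2-q)\,\phi_{G_n}^{A_n}[o\lr A_n]\ge(2-q)\,\phi^1[o\lr\infty].$$
    It remains to let $n$ tend to infinity.
  \end{proof}

\item For $q=2$, Lemma~\ref{lem:GHS} below is the inequality of Griffiths, Hurst
  and Sherman \cite{GHS70}, and Lemma~\ref{lem:three} is a special case of the
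  inequality of Ding, Song and Sun \cite{DSS23}. The device of singling out one
  color of probability $1/q$ when $q$ is not an integer appears in
  \cite{BGJ96,CM98}.
\end{enumerate}

\subsection{Preliminaries}

For $q=1$, the free and wired measures coincide and there is nothing to prove. We
therefore assume that $1<q<2$, and we set
$$\lambda:=q-1\qquad\text{and}\qquad\kappa:=2-q=1-\lambda.$$
Both sides of each inequality in Theorem~\ref{thm:comparison} are continuous in
the edge parameters. We may thus assume that $0<p_e<1$, and work with the weights
$w_e:=p_e/(1-p_e)$. We write $G\setminus e$ for the graph $(V,E\setminus\{e\})$,
and we omit braces around singletons.

\paragraph{Coloring the clusters.} For $A,S\subset V$, define
$$Z_G(A,S):=\sum_{\omega\,:\,A\nlr S}q^{k(\omega;A\cup S)}\prod_{e\in\omega}w_e
  \qquad\text{and}\qquad Z_G(A):=Z_G(A,\emptyset).$$
Note that $Z_G(A,S)>0$ if $A$ and $S$ are disjoint, and $Z_G(A,S)=0$ otherwise.

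For disjoint $A$ and $S$, sample $\omega$ with probability proportional to its
term in this sum. Color red the clusters meeting $A$, and blue those meeting $S$.
Color each remaining cluster independently, red with probability $1/q$ and gray
with probability $\lambda/q$. We denote the expectation by $\av{\cdot}_G^{A,S}$,
and by $\av{\cdot}_G^A$ if $S=\emptyset$. An admissible colored configuration has
probability proportional to
\begin{equation}\label{eq:weight}
  \lambda^{\#\{\text{gray clusters}\}}\prod_{e\in\omega}w_e.
\end{equation}
Let $\sfr_x$ be the indicator that $x$ is red. Let $\sfb_x$ be equal to $1$ if $x$
is blue, to $1/\lambda$ if $x$ is gray, and to $0$ if $x$ is red. On a cluster
that avoids $A\cup S$, both variables have conditional mean $1/q$ given $\omega$.
Consequently,
\begin{equation}\label{eq:ratio}
  \av{\sfr_x}_G^{A,S}=\frac{Z_G(A\cup x,S)}{Z_G(A,S)}\qquad\text{and}\qquad
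  \av{\sfb_x}_G^{A,S}=\frac{Z_G(A,S\cup x)}{Z_G(A,S)}.
\end{equation}
We write $\av{f;g}$ for the covariance and $\av{f;g;h}$ for the third joint
cumulant, that is, the expectation of the product of the three centered variables.
We will need the following properties.
\begin{itemize}
\item[{\bf P1}] If $u\notin S$, then conditioning $\av{\cdot}_G^{A,S}$ on
  $\sfr_u=1$ gives $\av{\cdot}_G^{A\cup u,S}$.
\item[{\bf P2}] If $e=\{a,u\}$ is an edge with $a\in A$, then every function $f$
  of the vertex colors satisfies
  $$\av{f}_G^{A,S}=\frac{\av{f\,(1+w_e\sfr_u)}_{G\setminus e}^{A,S}}
    {\av{1+w_e\sfr_u}_{G\setminus e}^{A,S}}.$$
\item[{\bf P3}] The quantity $\av{\sfr_x}_G^A$ is increasing in $A$ and in the
  weights. Moreover,
  $$\av{\sfr_x;\sfr_y}_G^A\ge0\qquad\text{and}\qquad
    \av{\sfr_x}_G^{A,S}\le\av{\sfr_x}_G^{A\cup S}.$$
\end{itemize}
The first two are read off from \eqref{eq:weight}. For {\bf P2}, note that $e$ may
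be open only if $u$ is red, and that its state does not affect the gray clusters.
The monotonicity in {\bf P3} follows from
$\av{\sfr_x}_G^A=(1+\lambda\phi_G^A[x\lr A])/q$. Combined with {\bf P1}, it gives
the sign of the covariance. For the last inequality, condition on the blue
clusters. What remains is the state $\av{\cdot}^A$ on a subgraph of $G$, and
monotonicity applies again.

\paragraph{Removing one edge.} In the setting of {\bf P2}, if $u\in A\cup S$, then
$\sfr_u$ is constant and $e$ has no effect on the law of the colors. Suppose now
that $u\notin A\cup S$, and set
$$\av{\cdot}_0:=\av{\cdot}_{G\setminus e}^{A,S},\qquad
  \av{\cdot}_1:=\av{\cdot}_{G\setminus e}^{A\cup u,S},\qquad
  \av{\cdot}_\theta:=(1-\theta)\av{\cdot}_0+\theta\av{\cdot}_1
  \quad\text{for }\theta\in[0,1].$$
Let $\pi:=\av{\sfr_u}_0>0$. By {\bf P1} and {\bf P2}, for functions of the colors,
\begin{equation}\label{eq:theta}
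  \av{\cdot}_G^{A,S}=\av{\cdot}_\theta\quad\text{with }
  \theta=\frac{w_e\pi}{1+w_e\pi},\qquad\text{and}\qquad
  \Delta f:=\av{f}_1-\av{f}_0=\frac{\av{\sfr_u;f}_0}{\pi}.
\end{equation}
Centering $f$ and $g$ under $\av{\cdot}_0$ and using {\bf P1}, we also find
\begin{equation}\label{eq:jump}
  \av{f;g}_1-\av{f;g}_0=\tfrac1\pi\av{\sfr_u;f;g}_0-\Delta f\,\Delta g.
\end{equation}
The law of total covariance, followed by \eqref{eq:jump}, gives
\begin{align}
  \av{f;g}_\theta&=(1-\theta)\av{f;g}_0+\theta\av{f;g}_1
    +\theta(1-\theta)\,\Delta f\,\Delta g\label{eq:cov1}\\
  &=\av{f;g}_0+\tfrac\theta\pi\av{\sfr_u;f;g}_0
    -\theta^2\,\Delta f\,\Delta g.\label{eq:cov2}
\end{align}
Similarly, with sums running over the three cyclic permutations of $(f,g,h)$,
\begin{align}
  \av{f;g;h}_\theta&-(1-\theta)\av{f;g;h}_0-\theta\av{f;g;h}_1\nonumber\\
  &=\theta(1-\theta)\Big[\sum\Delta f\,\big(\av{g;h}_1-\av{g;h}_0\big)
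    +(1-2\theta)\,\Delta f\,\Delta g\,\Delta h\Big]\nonumber\\
  &=\theta(1-\theta)\Big[\tfrac1\pi\sum\Delta f\,\av{\sfr_u;g;h}_0
    -2(1+\theta)\,\Delta f\,\Delta g\,\Delta h\Big].\label{eq:third}
\end{align}

\subsection{Proof of Theorem~\ref{thm:comparison}}

We deduce the theorem from the following lemma, whose proof is postponed to
Section~\ref{sec:three}.

\begin{lemma}\label{lem:three}
  For all disjoint sets $A,S\subset V$ and every $y\in V$,
  \begin{equation}\label{eq:three}
    \av{\sfr_y}_G^{A\cup S}+\lambda\,\av{\sfb_y}_G^{A,S}\le q\,\av{\sfr_y}_G^S.
  \end{equation}
\end{lemma}

In the language of the Potts model, fix the spin of $S$ and consider the
probability that $y$ carries this spin. The lemma says that its average over the
$q$ constant boundary conditions on $A$ is at most its value when $A$ is free.

\bigbreak
Fix $o$ and $A$ as in the theorem. Let $\alpha>0$ and $\beta\ge0$ satisfy
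\begin{equation}\label{eq:exponents}
  (\alpha q+\beta\lambda)^2+(\alpha+\beta)\lambda^2\le\alpha.
\end{equation}
For a spanning subgraph $H$ of $G$ and $S\subset V$, introduce
$$\Psi(H,S):=Z_H(S)^{1+\beta}\,Z_H(A\cup S)^{-\alpha-\beta}\,Z_H(A,S)^\alpha.$$
The three exponents add up to $1$, and $\Psi(H,S)=0$ if $S$ meets $A$.

\bigbreak
\noindent{\em Claim: If $S\cap A=\emptyset$ and $e=\{x,y\}$ is an edge of $H$ with
$x\in S$, then}
\begin{equation}\label{eq:super}
  \Psi(H,S)\ge\Psi(H\setminus e,S)+w_e\,\Psi(H\setminus e,S\cup y).
\end{equation}

\begin{proof}[Proof of the Claim]
  Regard $\Psi(H,S)$ as a function $\psi(w)$ of $w=w_e\in[0,\infty)$. Splitting
  according to the state of $e$ gives
  $$Z_H(A,S)=Z_{H\setminus e}(A,S)+w\,Z_{H\setminus e}(A,S\cup y),$$
  and the same identity holds for $Z_H(S)$ and $Z_H(A\cup S)$. Therefore
  $\psi(0)=\Psi(H\setminus e,S)$, and $\psi(w)/w$ tends to
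  $\Psi(H\setminus e,S\cup y)$ as $w$ tends to infinity. It is thus enough to show
  that $\psi$ is concave.

  Let $s_0$, $s_+$ and $s_-$ be the logarithmic derivatives in $w$ of $Z_H(S)$,
  $Z_H(A\cup S)$ and $Z_H(A,S)$ respectively. When $S$ is replaced by $S\cup y$,
  the edge $e$ only contributes a factor $1+w$ to each of these partition
  functions. Hence \eqref{eq:ratio} gives
  $$s_0=\frac{\av{\sfr_y}_H^S}{1+w},\qquad
    s_+=\frac{\av{\sfr_y}_H^{A\cup S}}{1+w},\qquad
    s_-=\frac{\av{\sfb_y}_H^{A,S}}{1+w}.$$
  Set $X:=s_+-s_0$ and $Y:=s_0-s_-$. By {\bf P3} and Lemma~\ref{lem:three},
  \begin{equation}\label{eq:XY}
    0\le X\le\lambda Y.
  \end{equation}
  Since the three partition functions are affine in $w$,
  $$\frac{\psi''}{\psi}=\big((1+\beta)s_0-(\alpha+\beta)s_++\alpha s_-\big)^2
    -\big((1+\beta)s_0^2-(\alpha+\beta)s_+^2+\alpha s_-^2\big).$$
  The exponents add up to $1$, so this expression is unchanged when the same
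  number is subtracted from $s_0$, $s_+$ and $s_-$. Subtracting $s_0$, and then
  using \eqref{eq:XY} and \eqref{eq:exponents}, we obtain
  \begin{align*}
    \frac{\psi''}{\psi}&=\big((\alpha+\beta)X+\alpha Y\big)^2
      +(\alpha+\beta)X^2-\alpha Y^2\\
    &\le Y^2\big[(\alpha q+\beta\lambda)^2+(\alpha+\beta)\lambda^2-\alpha\big]
    \le0.\qedhere
  \end{align*}
\end{proof}

Start from $(H,S)=(G,\{o\})$ and apply \eqref{eq:super} repeatedly. At each step,
use the first remaining edge touching $S$ in some fixed order, and discard the
terms in which $S$ meets $A$. Stop when no remaining edge touches $S$. This
procedure is the exploration of $\sfC_o$, the two terms in \eqref{eq:super}
corresponding to $e$ being closed or open. The final terms are thus indexed by the
possible values $C$ of $\sfC_o$ that avoid $A$. Let $S_C$ be the vertex set of
$C$, let $w_C$ be the product of the weights of its edges, and let $G_C$ be the
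graph $G$ without the edges touching $S_C$. We have shown that
\begin{equation}\label{eq:iterated}
  \sum_Cw_C\,\Psi(G_C,S_C)\le\Psi(G,\{o\}).
\end{equation}
The vertices of $S_C$ are isolated in $G_C$, so
$Z_{G_C}(A,S_C)=Z_{G_C}(A\cup S_C)$. Furthermore,
$$\frac{w_C\,Z_{G_C}(S_C)}{Z_G(o)}=\phi_G[\sfC_o=C]\qquad\text{and}\qquad
  \frac{w_C\,Z_{G_C}(A\cup S_C)}{Z_G(A\cup o)}=\phi_G^{A\cup o}[\sfC_o=C].$$
Dividing \eqref{eq:iterated} by $Z_G(o)^{1+\beta}Z_G(A\cup o)^{-\beta}$ yields
\begin{equation}\label{eq:renyi}
  \sum_C\phi_G[\sfC_o=C]^{1+\beta}\,\phi_G^{A\cup o}[\sfC_o=C]^{-\beta}
  \le\phi_G^{A\cup o}[o\nlr A]^\alpha.
\end{equation}
Set $m:=\phi_G^A[o\lr A]$. The density of $\phi_G^{A\cup o}$ with respect to
$\phi_G^A$ is proportional to $q$ on $\{o\lr A\}$ and to $1$ elsewhere. Hence
\begin{equation}\label{eq:density}
  \phi_G^{A\cup o}[\calE]=\frac{\phi_G^A[\calE]}{1+\lambda m}
  \qquad\text{for every }\calE\subset\{o\nlr A\}.
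\end{equation}

To prove Item~\ref{item:holder}, take $\alpha=\kappa/4$ and
$\beta=\kappa^2/(4\lambda)$. Since $q+\kappa=2$ and $1-\lambda^2=q\kappa$, we have
$\alpha q+\beta\lambda=\kappa/2$ and $\alpha-(\alpha+\beta)\lambda^2=\kappa^2/4$,
so \eqref{eq:exponents} holds. The sum in \eqref{eq:renyi} is at most $1$.
H\"older's inequality, applied to the sum over the clusters $C$ realizing $\calE$,
and \eqref{eq:density} give
$$\phi_G[\calE]\le\phi_G^{A\cup o}[\calE]^{\beta/(1+\beta)}
  \le\phi_G^A[\calE]^{\beta/(1+\beta)}.$$
This is the announced bound, because
$\beta/(1+\beta)=\kappa^2/(\kappa^2+4\lambda)=\kappa^2/q^2$.

To prove Item~\ref{item:arm}, take $\alpha=\kappa/q$ and $\beta=0$, for which
\eqref{eq:exponents} is again an equality. By \eqref{eq:renyi} and
\eqref{eq:density},
$$\phi_G[o\nlr A]\le\Big(\frac{1-m}{1+\lambda m}\Big)^{\kappa/q}\le1-\kappa m.$$
To check the last inequality, note that both sides equal $1$ at $m=0$, and that
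their logarithmic derivatives are $-\kappa/(1-\kappa m-\lambda m^2)$ and
$-\kappa/(1-\kappa m)$ respectively.\qed

\subsection{Proof of Lemma~\ref{lem:three}}\label{sec:three}

We need two correlation inequalities. Each is proved for all graphs and all sets
simultaneously, by induction on the number of edges. The assumption $q\le2$ enters
only in the case where no edge touches $A$.

\begin{lemma}[GHS inequality]\label{lem:GHS}
  For all $A\subset V$ and $x,y,z\in V$, we have
  $\av{\sfr_x;\sfr_y;\sfr_z}_G^A\le0$.
\end{lemma}

\begin{proof}
  Suppose first that no edge touches $A$. If one of the three vertices belongs to
  $A$, the cumulant vanishes. Otherwise, given $\omega$, the three variables have
  mean $1/q$, and distinct clusters are colored independently. Hence
  $$\av{\sfr_x;\sfr_y;\sfr_z}_G^A
    =\tfrac1q\big(1-\tfrac1q\big)\big(1-\tfrac2q\big)\,
    \phi_G^A[x\lr y,\ x\lr z]\le0.$$

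  Suppose now that $e=\{a,u\}$ is an edge with $a\in A$. If $u\in A$, we may delete
  $e$ and use the induction hypothesis. Otherwise, apply \eqref{eq:third} with
  $S=\emptyset$ and $(f,g,h)=(\sfr_x,\sfr_y,\sfr_z)$. The third cumulants under
  $\av{\cdot}_0$ and $\av{\cdot}_1$ that appear there are nonpositive by induction.
  The increments $\Delta f$, $\Delta g$ and $\Delta h$ are nonnegative by {\bf P3}.
  Thus $\av{f;g;h}_\theta\le0$ for every $\theta\in[0,1]$, and we conclude by
  \eqref{eq:theta}.
\end{proof}

\begin{lemma}\label{lem:cov}
  For all disjoint sets $A,S\subset V$ and all $x,y\in V$,
  $$\av{\sfr_x;\sfr_y}_G^{A,S}\ge\av{\sfr_x;\sfr_y}_G^{A\cup S}
    \qquad\text{and}\qquad
    -\lambda\,\av{\sfr_x;\sfb_y}_G^{A,S}\ge\av{\sfr_x;\sfr_y}_G^{A\cup S}.$$
\end{lemma}

\begin{proof}
  Suppose first that no edge touches $A$. If $x$ or $y$ belongs to $A$, all the
  covariances vanish, so assume that neither does. In both states, $\omega$ has law
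  $\phi_G^S$. Let $\tau:=\phi_G^S[x\lr y,\ x\nlr S]$. Let $I_x$ be the indicator of
  $\{x\lr S\}$, and let $c$ be the covariance of $I_x$ and $I_y$. By the FKG
  inequality, $c\ge0$.

  Under $\av{\cdot}_G^{A\cup S}$, the conditional mean of $\sfr_x$ given $\omega$ is
  $(1+\lambda I_x)/q$. Under $\av{\cdot}_G^{A,S}$, the conditional means of $\sfr_x$
  and $\sfb_x$ are $(1-I_x)/q$ and $(1+\lambda I_x)/q$. The law of total covariance
  gives
  $$\av{\sfr_x;\sfr_y}_G^{A\cup S}=\frac{\lambda\tau+\lambda^2c}{q^2},\qquad
    \av{\sfr_x;\sfr_y}_G^{A,S}=\frac{\lambda\tau+c}{q^2},\qquad
    \av{\sfr_x;\sfb_y}_G^{A,S}=-\frac{\tau+\lambda c}{q^2}.$$
  The first inequality holds because $\lambda\le1$, and the second is an equality.

  Suppose now that $e=\{a,u\}$ is an edge with $a\in A$. If $u\in A\cup S$, we may
  delete $e$ in both states, so assume that $u\notin A\cup S$. We use the notation
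  of \eqref{eq:theta}, with a superscript $-$ for the state $\av{\cdot}_G^{A,S}$ and
  a superscript $+$ for the state $\av{\cdot}_G^{A\cup S}$. By {\bf P3}, we have
  $0<\pi^-\le\pi^+$, and therefore $\theta^-\le\theta^+$.

  Let $g$ be either $\sfr_y$ or $-\lambda\sfb_y$. The induction hypothesis on
  $G\setminus e$ gives
  $$\av{\sfr_x;g}_0^-\ge\av{\sfr_x;\sfr_y}_0^+\qquad\text{and}\qquad
    \av{\sfr_x;g}_1^-\ge\av{\sfr_x;\sfr_y}_1^+.$$
  Together with $\pi^-\le\pi^+$ and {\bf P3}, it also gives
  $$\Delta^-\sfr_x=\frac{\av{\sfr_u;\sfr_x}_0^-}{\pi^-}\ge\Delta^+\sfr_x\ge0
    \qquad\text{and}\qquad
    \Delta^-g=\frac{\av{\sfr_u;g}_0^-}{\pi^-}\ge\Delta^+\sfr_y\ge0.$$
  Comparing the terms of \eqref{eq:cov1} one by one, we deduce that
  $\av{\sfr_x;g}_\theta^-\ge\av{\sfr_x;\sfr_y}_\theta^+$ for every $\theta\in[0,1]$.
  Moreover, \eqref{eq:cov2} and Lemma~\ref{lem:GHS} show that
  $\theta\mapsto\av{\sfr_x;\sfr_y}_\theta^+$ is nonincreasing. Therefore
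  \[\av{\sfr_x;g}_G^{A,S}=\av{\sfr_x;g}_{\theta^-}^-
    \ge\av{\sfr_x;\sfr_y}_{\theta^-}^+\ge\av{\sfr_x;\sfr_y}_{\theta^+}^+
    =\av{\sfr_x;\sfr_y}_G^{A\cup S}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
  Let $e=\{a,u\}$ be an edge with $a\in A$. By {\bf P2}, the derivative with respect
  to $w_e$ of the left-hand side of \eqref{eq:three} equals
  $$\frac{\av{\sfr_u;\sfr_y}_{G\setminus e}^{A\cup S}}
      {\big(1+w_e\av{\sfr_u}_{G\setminus e}^{A\cup S}\big)^2}
    +\frac{\lambda\,\av{\sfr_u;\sfb_y}_{G\setminus e}^{A,S}}
      {\big(1+w_e\av{\sfr_u}_{G\setminus e}^{A,S}\big)^2}.$$
  By {\bf P3}, the first numerator is nonnegative, and the first denominator is at
  least the second. By Lemma~\ref{lem:cov}, the sum of the two numerators is
  nonpositive. The derivative is therefore nonpositive.

  It follows that the left-hand side of \eqref{eq:three} can only increase when all
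  edges touching $A$ are deleted. Let $G'$ be the resulting graph. If $y\notin A$,
  then $\av{\sfr_y}_{G'}^{A\cup S}=\av{\sfb_y}_{G'}^{A,S}=\av{\sfr_y}_{G'}^S$. If
  $y\in A$, these three quantities equal $1$, $0$ and $1/q$ respectively. In both
  cases,
  $$\av{\sfr_y}_{G'}^{A\cup S}+\lambda\,\av{\sfb_y}_{G'}^{A,S}
    =q\,\av{\sfr_y}_{G'}^S\le q\,\av{\sfr_y}_G^S,$$
  where the last step uses {\bf P3}.
\end{proof}

\end{document}
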